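# Exact barriers and sharp rounding for hypergraph matchings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keevash and Mycroft proved that a complex with near-critical degrees has a perfect matching or is close to a space or divisibility barrier. We remove the assumption of downward closure and make the error in the space barrier linear in the degree deficit. We also replace the approximate divisibility barrier by an exact obstruction with boundedly many exceptional vertices. This follows from a theorem with no degree hypothesis: if a $k$-graph has a fractional perfect matching with weights $O(n^{1-k})$, then its matching number is the value of an integer program of bounded dimension. A key tool is a new rounding inequality, which also improves the best general bound obtained from the Rödl nibble.

## 1. Introduction

Throughout, $k\ge2$, $H$ is a $k$-graph on a set $V$ of $n$ vertices, and $\nu(H)$ is its matching number. For a partition $\mathcal P$ of $V$, the *index vector* $i_{\mathcal P}(S)$ lists the sizes of the intersections of $S$ with the parts. A *$\mathcal P$-type* is the index vector of an edge.

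### 1.1 Previous results

A *$k$-system* $J$ is a family of subsets of $V$ of size at most $k$, with $\emptyset\in J$. It is a *complex* if it is closed under taking subsets. Let $J_i$ be its family of $i$-sets, and let $\delta_i(J)$ be the least number of members of $J_{i+1}$ containing a member of $J_i$. Consider the condition
$$\delta_0(J)=n,\qquad \delta_i(J)\ge n-in/k-t\quad(1\le i<k).\tag{1}$$

The main theorem of Keevash and Mycroft [KM, Theorem 2.9] is as follows. Let $1/n\ll\alpha\ll\beta,\mu\ll1/k$ and $k\mid n$, and let $J$ be a complex satisfying (1) with $t=\alpha n$. Then one of the following holds.

- $J_k$ has a perfect matching.
- For some $j\in[k-1]$ and some set $S$ of size $jn/k$, all but $\beta n^k$ edges of $J_k$ have at most $j$ vertices in $S$.
- There is a partition into between $2$ and $k$ parts, each of size at least $\delta_{k-1}(J)-\mu n$, such that the lattice generated by the types having at least $\mu n^k$ edges contains no difference of distinct unit vectors.

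The third outcome does not preclude a perfect matching. They also find a matching missing at most $9k^2\alpha n$ vertices.

Han [H2] reproved the theorem without regularity. Lang [L] gave a general sufficient condition for perfect matchings, which requires almost all induced subgraphs of some bounded order to be free of barriers.

Exact criteria and polynomial-time algorithms are known under minimum degree conditions. They are due to Keevash, Knox and Mycroft [KKM] and Han [H1] for codegree down to $n/k$, and to Han and Treglown [HT] and Gan and Han [GH] for $\ell$-degree above the fractional matching threshold. That threshold is now known through the proof of Feige's conjecture; see [HZ, MS]. These criteria do not cover (1), or regular hypergraphs of small positive density.

### 1.2 New results

For a map $\varphi$ from $V$ to an abelian group, write $\varphi(S)=\sum_{v\in S}\varphi(v)$. A *$C$-bounded divisibility barrier* for $H$ consists of a set $Z\subseteq V$, an abelian group $A$ and a map $\varphi:V\to A$, with $|Z|,|A|\le C$, such that

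- $\varphi(e)=0$ for every edge $e$ disjoint from $Z$;
- $\varphi(V\setminus V(M))\ne0$ for every matching $M$ covering $Z$.

Such a barrier excludes a perfect matching. The second condition need only be checked for $|M|\le|Z|$. Obstructions of this shape originate in [KKM].

**Theorem 1.** *There is $C=C(k)$ such that the following holds for all $n$ divisible by $k$ and all integers $t\ge0$. Every $k$-system $J$ satisfying (1) has $\nu(J_k)\ge n/k-t-C$, and at least one of the following holds.*

1. *$J_k$ has a perfect matching.*
2. *For some $j\in[k-1]$, some set of $jn/k$ vertices spans at most $C(t+1)n^j$ edges of $J_{j+1}$.*
3. *$J_k$ has a $C$-bounded divisibility barrier. If $J$ is a complex, then $\varphi$ takes between $2$ and $k$ values on $V\setminus Z$, each at least $\delta_{k-1}(J)-C$ times.*

This contains the Keevash–Mycroft theorem, with $\beta=C(\alpha+1/n)$ and any $\mu>C/n$. Indeed, for a complex, outcome 2 leaves at most $C(t+1)n^{k-1}$ edges with more than $j$ vertices in the set. In outcome 3, take the fibres of $\varphi$ on $V\setminus Z$ and add $Z$ to one of them.

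The bound on $\nu(J_k)$ is sharp up to the constant $C$. To see this, take complete lower levels and let $J_k$ consist of the $k$-sets meeting a fixed set of size $n/k-t$.

The next two theorems have no degree hypothesis. A *fractional matching* $x$ gives the edges nonnegative weights, with total at most $1$ at each vertex. It is *perfect* if all these totals equal $1$. Put $|x|=\sum_ex_e$. For $K\ge1$, call an edge weighting *$K$-flat* if every weight is at most $Kn^{1-k}$. Define
$$\nu_{\mathcal P}(H)=\max\Big\{\sum_\sigma a_\sigma:\ a_\sigma\in\mathbb Z_{\ge0},\ \sum_\sigma a_\sigma\sigma\le i_{\mathcal P}(V)\Big\},$$
where $\sigma$ ranges over the $\mathcal P$-types. Always $\nu(H)\le\nu_{\mathcal P}(H)$.

**Theorem 2.** *There is $C=C(k,K)$ with the following properties.*

*(a) If $H$ has a $K$-flat fractional perfect matching, then $\nu(H)=\nu_{\mathcal P}(H)$ for some partition $\mathcal P$ with at most $C$ parts. For fixed $k$ and $K$, both $\mathcal P$ and $\nu(H)$ can be computed in polynomial time.*

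*(b) If $n\ge C$, then $\nu(H)\ge|x|-O_k(K)$ for every $K$-flat fractional matching $x$.*

**Theorem 3.** *There is $C=C(k,K)$ with the following property. Suppose that $H$ has a $K$-flat fractional perfect matching, and that every matching with at most $C$ edges extends to a fractional perfect matching. Then $H$ has a perfect matching if and only if it has no $C$-bounded divisibility barrier.*

Theorem 2(a) allows $H$ to be arbitrarily close to a space barrier. In Section 6 we show that it covers all systems satisfying (1) with $t=0$, and the hypergraphs of [KKM, H1, GH]. We also give a partite result there.

Theorem 2 applies to every $D$-regular $k$-graph with $D\ge\varepsilon n^{k-1}$. For large $n$, such a $k$-graph has a matching missing only $O_k(1/\varepsilon)$ vertices.

This is best possible. Take $r$ disjoint graph cliques of the same odd order at least $3$, with $r$ even, and a further set $B$ comprising a $(k-2)/k$ fraction of all vertices. Let the edges be the unions of a clique edge with $k-2$ vertices of $B$. This $k$-graph is regular of degree $\Theta_k(n^{k-1}/r)$, and every matching misses at least $r$ vertices.

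Our rounding inequality holds at every density. Put
$$x(S)=\sum_{e\supseteq S}x_e,\qquad \Phi_j(x)=\sum_{|S|=j}x(S)^2 .$$

**Theorem 4.** *Let $x$ be a fractional matching of $H$, let $w\in[0,1]^{E(H)}$, and let $0<p\le1$. Some matching has $w$-weight at least*
$$(1-p)\,w\cdot x-O_k\Big(\Phi_2(x)\log\frac1p+\sum_{j=3}^kp^{2-j}\Phi_j(x)\Big).$$

**Corollary 5.** *(a) If $x$ is a $K$-flat fractional matching and $K\le n$, then $\nu(H)\ge|x|-O_k(K\log(2n/K))$.*

*(b) If $H$ has maximum degree at most $D$ and every $j$-set lies in at most $D_j\le D$ edges, then*
$$\nu(H)\ge\Big(1-O_k\Big(\frac{D_2}{D}\log\frac{2D}{D_2}+\sum_{j=3}^k\Big(\frac{D_j}{D}\Big)^{1/(j-1)}\Big)\Big)\frac{|E(H)|}{D}.$$

*Proof.* Take $w\equiv1$, and use $\Phi_j\le\binom kj|x|\max_{|S|=j}x(S)$. In (a), $\Phi_j=O_k(Kn^{2-j})$; take $p=K/n$. In (b), take $x\equiv1/D$ and $p=\max_{j\ge2}(D_j/D)^{1/(j-1)}$. ∎

For $D$-regular $k$-graphs, Gould and Kelly [GK], improving on Vu [V], leave at most $nB^{-1+\gamma}\log^AD$ vertices uncovered. Here $\gamma>0$ is arbitrary, $A=A(k,\gamma)$, and
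$$1/B=\max\Big\{\sqrt{D_2/D},\ \max_{j\ge4}(D_j/D)^{1/(j-1)}\Big\}.$$
Corollary 5(b) removes both error factors, and replaces $\sqrt{D_2/D}$ by $(D_2/D)\log(2D/D_2)+\sqrt{D_3/D}$. For linear $3$-graphs it removes the factor $\log^{3/2}D$ from the bound of Alon, Kim and Spencer [AKS]. For nearly linear $k$-graphs with $k\ge4$, the bound of [KKMO] remains stronger where it applies.

## 2. Proof of Theorem 4

We maximise a penalised weight, and show that one edge can be taken at no net loss.

Let $c=c(k)>0$ be a constant fixed below. Define functions of $t\ge0$ by $\lambda_j(0)=0$ and
$$\lambda_2'=c,\qquad\lambda_j'=(j-2)\lambda_j+j\lambda_{j-1}\quad(3\le j\le k).$$
They are nonnegative, and $\lambda_2=ct$. For $j\ge3$ we have $\lambda_j=O_k(\exp((j-2)t))$. Indeed, the derivative of $\exp(-(j-2)t)\lambda_j$ is $j\exp(-(j-2)t)\lambda_{j-1}$, which is integrable by induction.

Write $p=\exp(-t)$, and put
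$$q(x)=\sum_{j=2}^k\lambda_j(t)\Phi_j(x),\qquad F(x,t)=(1-p)\,w\cdot x-q(x).$$
It suffices to show that, for every fractional matching $x$ and every $t\ge0$, some matching has weight at least $F(x,t)$. We use induction on $n$.

We may assume that $F$ takes a value $\varepsilon>0$. On the set where $F\ge\varepsilon$, the quantity $\Phi_2(x)$ is bounded away from zero, so $t$ is bounded. Hence $F$ attains its maximum. Fix a maximiser $(x,t)$. Then $t>0$, so
$$p\,w\cdot x=\sum_j\lambda_j'\Phi_j.\tag{2}$$
From now on $t$ is fixed, and $\Phi_j$ means $\Phi_j(x)$.

**Step 1: optimality in $x$.** Add each singleton $\{v\}$ as an edge, with $w$-weight $0$ and with the $x$-weight that brings the total at $v$ to $1$. Below, $e,e',f$ range over the edges and singletons of positive $x$-weight. Let $\chi_e$ be the indicator vector of $e$, so that $\sum_ex_e\chi_e=\mathbf1$.

Put $\kappa(e,e')=\sum_{S\subseteq e\cap e',\,|S|\ge2}\lambda_{|S|}\ge0$. Then $q(z)=\sum_{e,e'}\kappa(e,e')z_ez_{e'}$, and the gradient of $F$ at $x$ is
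$$g_e=(1-p)w_e-2\sum_{e'}\kappa(e,e')x_{e'}.$$
This vanishes on singletons. It is nonnegative on the other $e$, since their weights can be decreased. Therefore
$$0\le g_e\le1,\qquad\sum_{e'}\kappa(e,e')x_{e'}\le\tfrac12.\tag{3}$$
If $\sum_ez_e\chi_e=0$, then small perturbations of $x$ in both directions $\pm z$ are feasible. So
$$\sum_ez_e\chi_e=0\quad\Longrightarrow\quad g\cdot z=0.\tag{4}$$

**Step 2: a projection kernel.** Write $Q=\sum_ex_e\chi_e\chi_e^{\mathsf T}=I+A$. The symmetric matrix $A$ has nonnegative entries, zero diagonal and row sums at most $k-1$. Also $\operatorname{tr}A^2=2\Phi_2$.

Let $Q^+$ be the pseudoinverse of $Q$, and define
$$\Pi(e,f)=\chi_e^{\mathsf T}Q^+\chi_f,\qquad Y(e,f)=|e\cap f|-\Pi(e,f),\qquad R(e,f)=\chi_e^{\mathsf T}AQ^+A\chi_f .$$
Each $\chi_f$ lies in the range of $Q$, so
$$\sum_ex_e\Pi(e,f)\chi_e=\chi_f,\qquad\sum_fx_f\Pi(e,f)\Pi(e',f)=\Pi(e,e').\tag{5}$$
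For the same reason $Q^+\chi_f=\chi_f-AQ^+\chi_f$. Since $A$ and $Q^+$ commute, this gives
$$Y(e,f)=\chi_e^{\mathsf T}AQ^+\chi_f=\chi_e^{\mathsf T}A\chi_f-R(e,f).\tag{6}$$
The kernel $R$ is positive semidefinite, so $2|R(e,f)|\le R(e,e)+R(f,f)$. Taking traces gives
$$\sum_ex_eR(e,e)=\sum_{e,f}x_ex_fY(e,f)^2=\operatorname{tr}(A^2Q^+Q)\le2\Phi_2.\tag{7}$$
Using (6), (7) and $\sum_fx_f|e\cap f|\le k$, we obtain
$$\sum_{e,f}x_ex_f|e\cap f|\,|Y(e,f)|\le\operatorname{tr}(QAQ)+2k\Phi_2=O_k(\Phi_2).\tag{8}$$
Here $\operatorname{tr}(QAQ)=2\operatorname{tr}A^2+\operatorname{tr}A^3\le(k+1)\operatorname{tr}A^2$. Finally,
$$\sum_{e,f}x_ex_f\binom{|e\cap f|}2=\Phi_2.\tag{9}$$

**Step 3: deleting $f$.** Put $d^f_e=-x_e\Pi(e,f)$. By (5), the signed weighting $x+d^f$ has vertex totals $\mathbf1-\chi_f$. Obtain $y^f$ from it by setting to zero all negative coordinates and all coordinates $e$ meeting $f$.

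Thus $y^f=x+d^f+r^f$ with $r^f_e=x_e\rho(e,f)$, where $\rho=\Pi-1$ on the coordinates set to zero and $\rho=0$ elsewhere. Define
$$\eta_f=\sum_ex_e\big(|\rho(e,f)|+\rho(e,f)^2+Y(e,f)^2\big).$$
If $e\cap f=\emptyset$ and $\rho\ne0$, then $|Y|=\Pi>1$, so $|\rho|+\rho^2\le2Y^2$. If $e$ meets $f$, then $\rho=|e\cap f|-1-Y$, so
$$|\rho|+\rho^2\le(2k+1)\binom{|e\cap f|}2+|e\cap f|\,|Y|+2Y^2 .$$
By (7)–(9), $\sum_fx_f\eta_f\le c_1\Phi_2$, where $c_1$ depends on $k$ but not on $c$. We take $c=1+(2k+1)c_1$.

Since $|\Pi|\le k+|Y|$, we have
$$2|\Pi(e,f)\rho(e',f)|\le2k|\rho(e',f)|+Y(e,f)^2+\rho(e',f)^2 .$$
Also $q(r^f)\le\frac12\sum_ex_e\rho(e,f)^2$ by (3). Together with (3), these bounds give
$$q(d^f+r^f)\le q(d^f)+k\eta_f,\qquad g\cdot r^f\ge-\eta_f .$$

The total excess of $y^f$ over the vertex constraints is at most $k\eta_f$. Discard the singletons, and reduce the remaining weights by at most $k\eta_f$ in total to obtain a fractional matching $x^f$ of $H-f$. This does not increase $q$. Since $F(x+z)=F(x)+g\cdot z-q(z)$, we get
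$$F(x^f)\ge F(x)+g\cdot d^f-q(d^f)-(2k+1)\eta_f.\tag{10}$$

**Step 4: averaging.** By (5), the weighting $x+\sum_fx_fd^f$ has all vertex totals zero. So (4) gives
$$\sum_fx_f\,g\cdot d^f=-g\cdot x=-(1-p)\,w\cdot x+2q(x).$$
By (6), $\Pi(e,e')\le|e\cap e'|+\frac12(R(e,e)+R(e',e'))$. Put $\Phi_{k+1}=0$. Then (5), (3) and (7) give
$$\begin{aligned}\sum_fx_fq(d^f)&=\sum_{e,e'}\kappa(e,e')x_ex_{e'}\Pi(e,e')\\&\le\sum_{2\le|S|\le k}\lambda_{|S|}\sum_vx(S\cup\{v\})^2+\Phi_2\\&=\sum_j\lambda_j\big(j\Phi_j+(j+1)\Phi_{j+1}\big)+\Phi_2 .\end{aligned}$$
Substituting in (10), and using the definition of the $\lambda_j$ and then (2), we find
$$\sum_fx_f\big(w_f+F(x^f)-F(x)\big)\ge p\,w\cdot x-\sum_j\lambda_j'\Phi_j=0.$$
So some $f$ has $w_f+F(x^f)\ge F(x)$. Apply the induction hypothesis to $H-f$, and add $f$ to the resulting matching unless it is a singleton. ∎

## 3. A lattice lemma

In Sections 3 and 4, unless stated otherwise, $n$ is large and $x$ is a $K$-flat fractional perfect matching. In particular $x(\{u,v\})\le K/n$ for $u\ne v$. Write $x[\tau]$ for the total weight of the edges of type $\tau$. Put $s=\lceil4K\rceil$ and $T=s^k$.

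The next lemma uses absorption [RRS], reachability [LM], and the partition and lattice arguments of [H1, HT].

**Lemma 6.** *Given $\gamma_0>0$, there is a finite subset of $(0,\gamma_0]$, depending only on $k,K,\gamma_0$, with the following property. One can find in polynomial time a member $\gamma$ of this set, a partition $\mathcal Q$ with at most $s$ parts, and a set of $\mathcal Q$-types, called robust, such that:*

*(i) the edges of non-robust types have total weight at most $\gamma n$;*

*(ii) $H[W]$ has a perfect matching whenever $|W|\ge(1-2k\gamma)n$ and $i_{\mathcal Q}(W)$ lies in the lattice $\Lambda$ generated by the robust types.*

*Proof.* **The partition.** Call $e$ *heavy* if $x_e\ge n^{1-k}/2$. Let $L_v$ be the family of $(k-1)$-sets forming a heavy edge with $v$. Heavy edges have weight at least $1/2$ at $v$, so $|L_v|\ge n^{k-1}/(2K)$.

Join distinct $u,v$ in a graph $\Gamma$ if $|L_u\cap L_v|\ge n^{k-1}/s^2$. This graph has no independent set of size $s$, since the union of the corresponding families would have more than $n^{k-1}$ members.

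Choose $1=\varepsilon_0\gg\varepsilon_1\gg\dots\gg\varepsilon_{s(T+2)}$, each sufficiently small in terms of its predecessor and $k,K,\gamma_0$. Call $u,v$ *$i$-close* if $u=v$ or, for some $1\le\ell\le2^i$, they are joined by at least $\varepsilon_in^{\ell-1}$ walks of length $\ell$ in $\Gamma$.

Let $d_i$ be the largest size of a set with no two $i$-close members. Then $s>d_0\ge d_1\ge\dots\ge1$. So $d_a=d_b=:d$ for some $a\ge1$ and $b=a+T+2$.

Choose $c_1,\dots,c_d$, no two of them $b$-close. Since $d_a=d$, every vertex is $a$-close to some $c_j$. Let $V_j$ consist of the vertices that are $a$-close to $c_j$ and to no other $c_i$, and let $V_0$ be the remainder. These sets form $\mathcal Q$. For $j\ge1$, any two vertices of $V_j$ are $a$-close. Otherwise they could together replace $c_j$, contradicting $d_a=d$.

Classify the vertices of $V_0$ by two of the $c_j$ to which they are $a$-close, and by the two walk lengths. Concatenating walks shows that each class has fewer than $\varepsilon_b\varepsilon_a^{-2}n$ vertices. Thus
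$$|V_0|\le s^24^a\varepsilon_b\varepsilon_a^{-2}n<\varepsilon_{b-1}n.$$

There are at most $T$ types, so for some $a\le i\le b-2$ no type has weight in $[\varepsilon_{i+1}n,\varepsilon_in)$. Put $\mu=\varepsilon_i$ and $\gamma=T\varepsilon_{i+1}$, and call $\tau$ robust if $x[\tau]\ge\mu n$. Then (i) holds, and no robust type meets $V_0$. All these steps take polynomial time.

**Absorbers.** Put $r=k2^a$. An *absorber* for a $k$-set $S$ is a sequence of $r$ disjoint edges, disjoint from $S$, whose union with $S$ spans a perfect matching. A *random edge* equals $e$ with probability $kx_e/n$.

We claim that if $i_{\mathcal Q}(S)$ is robust, then $r$ independent random edges form an absorber for $S$ with probability at least some $\beta=\beta(k,K,\mu)>0$.

Write $S=\{u_1,\dots,u_k\}$. There are at least $\mu n^k/(2K)$ edges $\{v_1,\dots,v_k\}$ avoiding $S$, with each $v_j$ in the part of $u_j$. For each $j$, choose a walk $u_j=z_0,\dots,z_{\ell_j}=v_j$ of a length witnessing $a$-closeness, and choose sets $B_h\in L_{z_{h-1}}\cap L_{z_h}$. List the edges $B_h\cup\{z_h\}$ from all $k$ walks, and pad the list to length $r$ with arbitrary heavy edges.

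Restricting to the most frequent tuple $(\ell_1,\dots,\ell_k)$, we obtain $\Omega(n^{kr})$ lists. Only $O(n^{kr-1})$ of them repeat a vertex or meet $S$. Each other list is an absorber: use the edges $B_h\cup\{z_{h-1}\}$, the edge $\{v_1,\dots,v_k\}$, and the padding. Each list has probability $\Omega(n^{-kr})$, which proves the claim.

**An almost perfect matching.** There is $C_1=C_1(k,K)$ such that every $u\in\Lambda$ is an integer combination $\sum c_\tau\tau$ of robust types with $\sum|c_\tau|\le C_1\|u\|_1$. To see this, fix a lattice basis for each of the finitely many possible sets of types.

Choose $p$ with $\gamma\ll p\ll\beta,\mu,1/r,1/C_1$. Sample $m=\lfloor pn/k\rfloor$ independent random edges, and let $U$ be their union. Split the sequence into consecutive blocks of length $r$. By Chernoff's bound, with high probability:

- each robust type occurs at least $\mu m/2$ times;
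- each $k$-set with robust index vector has at least $\beta m/(2r)$ absorbers among the blocks.

Discard the sampled edges that are non-robust or meet another sampled edge. Their expected number is at most $p\gamma n+p^2n$. So with probability at least $1/2$ we discard at most $4p^2n$.

Put $\theta=\exp(-p)$. A random edge meets a set $S$ of bounded size with probability $k|S|/n+O(n^{-2})$. So $S$ avoids $U$ with probability $\theta^{|S|}+o(1)$.

Put $y_e=\theta^{1-k}x_e$ if $e$ avoids $U$, and $y_e=0$ otherwise. Let $Y_v=\sum_{e\ni v}y_e$, and let $I_v$ indicate that $v\notin U$. Pairs of edges through $v$ that share another vertex contribute $O(1/n)$ to $\sum_{e,e'\ni v}x_ex_{e'}$. Hence $\mathbb EI_v$, $\mathbb EY_vI_v$ and $\mathbb EY_v^2$ all equal $\theta+o(1)$. It follows that $\sum_v|Y_v-I_v|=o(n)$ with high probability.

Fix an outcome with all these properties. Delete the non-robust edges from $y$, and reduce weights to remove any excess at vertices. This gives a $2K$-flat fractional matching avoiding $U$, of size at least $(n-|U|)/k-2\gamma n-o(n)$. Apply Corollary 5(a) to its support, and add the retained sampled edges. We obtain a matching $M$ of robust edges that misses at most $5kp^2n$ vertices.

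**Completion.** Let $W$ be as in (ii). Delete from $M$ the at most $2k\gamma n$ edges not contained in $W$. The uncovered part of $W$ has at most $6kp^2n$ vertices, and its index vector lies in $\Lambda$. Write this vector as $\sum c_\tau\tau$ with $\sum|c_\tau|\le6kC_1p^2n$.

Whenever $c_\tau<0$, delete $|c_\tau|$ further edges of type $\tau$ from $M$. The uncovered part of $W$ now splits into at most $6kC_1p^2n$ sets of size $k$ with robust index vectors. Absorb these sets using distinct intact blocks. Both operations are possible because only $O_{k,K}(p^2n)$ sampled edges are lost or used, which is much less than $\mu m/2$ and $\beta m/(2r)$. ∎

## 4. Proof of Theorem 2

It remains to select the edges of non-robust types with bounded error. We use the proximity argument of Cook, Gerards, Schrijver and Tardos [CGST].

**Lemma 7.** *There is an integer $q=q(k,N)\ge1$ with the following property. Let $\mathcal R$ have at most $N$ parts, and let $a$ be feasible for the program defining $\nu_{\mathcal R}(H)$. Then there is a feasible $b$ with $\sum b_\sigma\ge\sum a_\sigma$, such that each $b_\sigma$ lies between $a_\sigma$ and $x[\sigma]$, and $|b_\sigma-x[\sigma]|\le q$.*

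*Proof.* Append slack variables to $a$, and zero slacks to $(x[\sigma])_\sigma$. This gives two solutions $\hat a,\hat x$ of the same linear equations. Intersect the kernel of these equations with an orthant containing $\hat a-\hat x$. The resulting cone is one of finitely many, so it has integer generators of bounded size.

By Carathéodory's theorem, $\hat a-\hat x=\sum\mu_ig_i$ for boundedly many generators $g_i$, with $\mu_i\ge0$. Take $\hat b=\hat a-\sum\lfloor\mu_i\rfloor g_i$. It is integral, lies coordinatewise between $\hat a$ and $\hat x$, and is within bounded distance of $\hat x$. Its slacks are at most those of $\hat a$, so $\sum b_\sigma\ge\sum a_\sigma$. ∎

### 4.1 Rare edges

Put
$$N=s2^T,\qquad T_1=N^k,\qquad q=q(k,N),\qquad\eta=\frac1{4kqT_1^2}.$$
Apply Lemma 6 with $\gamma_0=\eta^2/(4kK)$.

The *profile* of a vertex $v$ is the set of non-robust $\mathcal Q$-types having weight at least $\eta$ at $v$. Let $X$ be the set of vertices with nonempty profile, so $|X|\le k\gamma n/\eta$. Refine $\mathcal Q$ by profiles to obtain a partition $\mathcal R$, with at most $N$ parts and at most $T_1$ types.

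An $\mathcal R$-type $\sigma$ determines a $\mathcal Q$-type $\bar\sigma$. We call $\sigma$:

- *rare* if $\bar\sigma$ is not robust;
- a *star* if it is rare, it has exactly one vertex in $X$, and the profile of that vertex contains $\bar\sigma$;
- *light* if it is rare but not a star;
- *tiny* if it is light and $x[\sigma]<1/T_1$.

A light type $\sigma$ has weight at most $\eta$ at every vertex $v$. This is immediate if $\bar\sigma$ is not in the profile of $v$. Otherwise each edge of type $\sigma$ through $v$ contains another vertex of $X$, and these edges weigh at most $|X|K/n\le\eta$ in total.

We use two extension properties.

**(L)** *Let $0\le b_\sigma\le x[\sigma]+q$ be integers indexed by the light types. A matching consisting of $b_\sigma$ edges of each tiny type extends to one consisting of $b_\sigma$ edges of each light type.*

Treat the remaining light types in increasing order of weight. While we treat $\sigma$, each type considered so far has at most $x[\sigma]+q\le2qT_1x[\sigma]$ chosen edges. So at most $2kqT_1^2x[\sigma]$ vertices are used. The edges of type $\sigma$ meeting them weigh at most $x[\sigma]/2$, so another edge is available.

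**(S)** *Let $M_1$ be a matching. Assign to some vertices $v\in X\setminus V(M_1)$ a type $\tau_v$ from their profiles. Then $M_1$ can be extended by edges $e_v$ of $\mathcal Q$-type $\tau_v$ with $e_v\cap X=\{v\}$, provided the final number of edges is at most $2\gamma n$.*

Choose the edges greedily. The edges through $v$ that meet a used vertex or $X\setminus\{v\}$ weigh at most $(2k\gamma n+|X|)K/n<\eta$, so a suitable $e_v$ exists.

### 4.2 Proof of (a)

For each $\mathcal R$-type, take all inclusion-minimal vertex covers, of size at most $kqT_1$, of the edges of that type. Branching on an uncovered edge shows that there are at most $k^{kqT_1}$ such covers, and finds them. Let $S$ be the union of all these covers. Obtain $\mathcal P$ from $\mathcal R$ by making each vertex of $S$ a singleton part. Then $\mathcal P$ has boundedly many parts.

Represent an optimal solution for $\nu_{\mathcal P}(H)$ by a list of edges, with repetition allowed. Each vertex of $S$ occurs at most once in the list. Let $a_\sigma$ count the listed edges of $\mathcal R$-type $\sigma$, and take $b$ from Lemma 7.

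For tiny $\sigma$ we have $x[\sigma]<1$, so $b_\sigma\le\min(a_\sigma,q)$. Select $b_\sigma$ listed edges of each tiny type, and call them $e_1,\dots,e_m$, where $m\le qT_1$. Successively choose an edge $e_i'$, of the same $\mathcal R$-type as $e_i$, avoiding
$$F_i=e_1'\cup\dots\cup e_{i-1}'\cup\big((e_{i+1}\cup\dots\cup e_m)\cap S\big).$$
By construction $F_i$ avoids $e_i\cap S$. If no choice existed, $F_i$ would contain one of the minimal covers above. That cover would lie in $S$ and meet $e_i$, a contradiction. So the $e_i'$ exist, and they form a matching.

Now apply (L) and then (S). The inequality $\sum b_\sigma\sigma\le i_{\mathcal R}(V)$ leaves enough uncovered vertices in each part of $X$ for the stars. We obtain a matching $M_0$ consisting of $b_\sigma$ edges of each rare type, and $|M_0|\le\gamma n+qT_1$.

Choose $W\subseteq V\setminus V(M_0)$ with $i_{\mathcal R}(W)=\sum_{\sigma\text{ not rare}}b_\sigma\sigma$. By Corollary 5(a),
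$$\sum b_\sigma\ge\nu_{\mathcal P}(H)\ge\nu(H)\ge n/k-O(\log n),$$
so $|W|\ge(1-2k\gamma)n$. By Lemma 6, $H[W]$ has a perfect matching. Hence $\nu(H)\ge\sum b_\sigma\ge\nu_{\mathcal P}(H)$, as required.

For the algorithm, find $x$ by linear programming, construct $\mathcal P$, and solve the integer program by enumeration. For bounded $n$, use the partition into singletons. ∎

### 4.3 Proof of (b)

We use the Shapley–Folkman lemma [St]: a point of $\sum_i\operatorname{conv}(S_i)$, where $S_i\subseteq\mathbb R^s$, is a sum of points $z_i\in\operatorname{conv}(S_i)$ with $z_i\in S_i$ for all but at most $s$ indices. Vector errors below are measured in the $\ell_1$-norm.

First suppose that $x$ is perfect. For each part $Y\subseteq X$ of $\mathcal R$, put
$$m_Y=\frac{\sum_{\sigma\text{ star},\ \sigma_Y=1}x[\sigma]\bar\sigma}{|Y|-\sum_{\sigma\text{ light}}x[\sigma]\sigma_Y}.$$
The denominator is at least $(1-T_1\eta)|Y|>0$. It is also at least the total weight in the numerator. So $m_Y$ lies in the convex hull of $0$ and the profile of $Y$.

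For light $\sigma$ put $\sigma^*=\bar\sigma-\sum_{Y\subseteq X}\sigma_Ym_Y$, so that $\|\sigma^*\|_1\le k+k^2$. Then
$$u:=\sum_{\sigma\text{ rare}}x[\sigma]\bar\sigma=\sum_{Y\subseteq X}|Y|m_Y+\sum_{\sigma\text{ light}}x[\sigma]\sigma^*.$$
Set $b_\sigma=0$ for the tiny types, whose total weight is at most $1$. By Shapley–Folkman, we can round each other light weight up or down to an integer $b_\sigma$, changing the last sum by $O_k(s)$ in all. Let $M_1$ be the matching given by (L). Then
$$i_{\mathcal Q}(V(M_1))+\sum_{Y\subseteq X}|Y\setminus V(M_1)|\,m_Y=u+O_k(s).$$

Apply Shapley–Folkman again, with one summand $m_Y$ for each vertex of $X\setminus V(M_1)$. We can replace each summand by $0$ or by a member of that vertex's profile, with total error $O_k(s)$. Since $\|u\|_1\le k\gamma n$, property (S) gives a matching $M_0$ with $i_{\mathcal Q}(V(M_0))=u+O_k(s)$.

By Carathéodory's theorem, $i_{\mathcal Q}(V)-u$ is a nonnegative combination of at most $s$ robust types. Rounding down gives integers $c_\tau\ge0$ with
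$$\sum c_\tau\tau=i_{\mathcal Q}(V\setminus V(M_0))+O_k(s).$$
While some coordinate on the left exceeds the number of available vertices in its part, decrease a contributing $c_\tau$ by one. After $O_k(s)$ steps, the left side is the index vector of a set $W\subseteq V\setminus V(M_0)$. Lemma 6 gives a perfect matching of $H[W]$. Together with $M_0$, it misses $O_k(s)=O_k(K)$ vertices.

For general $x$, scale it down so that $|x|$ is an integer, losing less than $1$. Add $n$ isolated vertices. Let $d_v$ be the total weight at $v$, and put $m=\sum_v(1-d_v)$, an integer in $[n,2n]$. Add a further set $B$ of $(k-1)m$ vertices. For each $v\notin B$ and each $(k-1)$-subset of $B$, add their union as an edge of weight $(1-d_v)/\binom{|B|}{k-1}\le n^{1-k}$.

The result is an $O_k(K)$-flat fractional perfect matching of size $|x|+m$. Every matching uses at most $m$ new edges, so the perfect case gives $\nu(H)\ge|x|-O_k(K)$. ∎

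## 5. Proof of Theorem 3

A barrier excludes a perfect matching, so suppose that $H$ has no perfect matching. Take $\mathcal P$ from Theorem 2(a), and let $T$ now be a bound on the number of its types.

Choose $R_1=R_1(k,K)\ge1$ with the following property. In a lattice generated by any set of $\mathcal P$-types, each vector of $\ell_1$-norm at most $kT$ is an integer combination of those types with coefficients at most $R_1$ in absolute value.

Put $R_{i+1}=2k^2TR_i$. For some $i\le T+1$, there is no type whose edges have matching number in $[R_i,R_{i+1})$. Call a type *poor* if this matching number is below $R_i$, and *rich* otherwise. Let $Z$ be the set of vertices covered by a maximum matching of each poor type. Then $|Z|\le kTR_i$, and every edge avoiding $Z$ is rich.

Let $L$ be the lattice generated by the rich types. Write $\mathbb Z^{\mathcal P}/L=A\oplus\mathbb Z^m$ with $A$ finite. There are finitely many possibilities for $L$, so $|A|$ is bounded. Let $\varphi(v)$ be the $A$-component of the class of $i_{\mathcal P}(\{v\})$. Then $\varphi$ vanishes on edges avoiding $Z$.

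Suppose that a matching $M$ covers $Z$ and $\varphi(V\setminus V(M))=0$. After deleting the edges that avoid $Z$, we may assume $|M|\le|Z|$. Greedily add $R_1$ edges of every rich type, which is possible by the choice of $R_{i+1}$.

The enlarged matching has bounded size, so it extends to a fractional perfect matching. Outside $M$, this uses only rich edges. Consequently
$$u:=i_{\mathcal P}(V\setminus V(M))=\sum_{\tau\text{ rich}}z_\tau\tau\qquad\text{with real }z_\tau\ge R_1.$$
Thus the class of $u$ is a torsion element. Its $A$-component vanishes, so $u\in L$.

The vector $u-\sum\lfloor z_\tau\rfloor\tau$ lies in $L$ and has norm at most $kT$. By the choice of $R_1$, the vector $u$ is therefore a nonnegative integer combination of types. Adding the types of $M$ gives $\nu_{\mathcal P}(H)=n/k$, a contradiction. So $(Z,A,\varphi)$ is a barrier. ∎

## 6. Degree conditions

### 6.1 Flat fractional matchings

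We refine the separating hyperplane arguments of [RRS, KM]. Let $J$ satisfy (1) with $k\mid n$, and put $h=n/k$ and $K=k!(3k)^k$.

By the minimax theorem, $J_k$ has a $K$-flat fractional matching of size $h'$ provided the following holds. For every $y\in\mathbb R_{\ge0}^V$, some nonnegative $K$-flat weighting $x$ of total weight $h'$ satisfies
$$\sum_ex_ey(e)\le y(V).\tag{11}$$
Given $y$, identify $V$ with $[n]$ so that $y_1\le\dots\le y_n$. Put $t_0=0$ and $t_j=t$ for $j\ge1$. By (1), the $\ell$th smallest vertex extending a given $j$-edge is at most $jh+t_j+\ell$.

**Lemma 8.** *If $t<h$, then $J_k$ has a $K$-flat fractional matching of size $h-t$.*

*Proof.* Build a random edge one vertex at a time. Choose each of the first $k-1$ vertices uniformly among the $h$ smallest extensions, and the last among the $h-t$ smallest. Let $x$ be $h-t$ times the resulting distribution. Its weights are at most $k!h^{1-k}$. The upper bounds $jh+t+\ell$ are distinct for distinct pairs $(j,\ell)$, and each pair receives weight at most $1$. So (11) holds. ∎

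**Lemma 9.** *Put $s=(8k)^k(t+1)$, and suppose $s\le h/2$. Suppose that, for each $j\in[k-1]$, every set of $jh$ vertices spans at least $2sn^j$ edges of $J_{j+1}$. Then $J_k$ has a $K$-flat fractional perfect matching.*

*Proof.* Put $m=\lfloor h/2\rfloor$. To *complete* an edge of $J$, repeatedly add a vertex chosen uniformly among its $m$ smallest extensions.

Let $\mu_0$ be the distribution obtained by completing $\emptyset$. For $j\in[k-1]$, let $\mu_j$ be obtained by completing a uniformly random $(j+1)$-edge inside $[jh-s]$. There are at least $sn^j$ such edges. Put
$$\varepsilon_j=(8k)^{k-j}(t+1)/h,\qquad\varepsilon=\sum_{j=1}^{k-1}\varepsilon_j\le\frac s{4n},\qquad\mu=(1-\varepsilon)\mu_0+\sum_{j=1}^{k-1}\varepsilon_j\mu_j.$$
Each of the $k$ summands gives any edge mass at most $k!m^{-k}$. So $x=h\mu$ is $K$-flat.

Let $g(r)=\mathbb E_\mu|e\cap[r]|-r/h$, and define $g_i$ likewise from $\mu_i$. By summation by parts, (11) follows if $g(r)\ge0$ for all $r<n$.

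Write $r=jh+u$ with $0\le u<h$, and put
$$\psi(r)=\min\{1,(u-t_j)_+/m\}-u/h.$$
Always $g_i(r)\ge-r/h$. If $r\ge ih$, then $g_i(r)\ge\psi(r)$. Indeed, the first $j$ vertices then lie in $[jh]$, and the next lies in $[r]$ with probability at least $\min\{1,(u-t_j)_+/m\}$. Moreover, $\psi(r)\ge0$ when $u\ge2t_j$, and $\psi(r)\ge-2t/h$ always. There are three cases.

*Case 1: $|r-ih|\le s$ for some $i\in[k-1]$.* Then $g_i(r)\ge i+1-r/h\ge1/2$, so
$$g(r)\ge\frac{\varepsilon_i}2-\frac{2t}h-k\sum_{i'>i}\varepsilon_{i'}\ge0.$$

*Case 2: Case 1 fails and $r>(k-1)h$.* Then $g_i(r)\ge\psi(r)\ge0$ for every $i$.

*Case 3: Case 1 fails and $r<(k-1)h$.* Then $\psi(r)\ge\min\{r,s/2\}/h\ge rs/(2nh)$. So $g(r)\ge rs/(4nh)-\varepsilon r/h\ge0$. ∎

### 6.2 Proof of Theorem 1

The bound on $\nu(J_k)$ follows from Lemma 8 and Theorem 2(b). It is trivial if $n$ is bounded or $t\ge h$.

Let $C'$ be the constant of Theorem 3 for the above $K$, and take $C$ large in terms of $k$ and $C'$. Suppose that outcomes 1 and 2 fail. Then $C(t+1)<n$.

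Let $M$ be a matching with at most $C'$ edges, possibly empty. The system $J-V(M)$ satisfies (1) on its own vertex set, with $t+kC'$ in place of $t$. Every set of $j(h-|M|)$ of its vertices spans at least $(C(t+1)-kC')n^j$ edges of size $j+1$. So Lemma 9 applies to $J-V(M)$. This verifies both hypotheses of Theorem 3, which gives a $C'$-bounded barrier.

Now let $J$ be a complex. Each $v\notin Z$ lies in an edge $e\in J_k$ avoiding $Z$, found greedily. The set $e\setminus\{v\}$ has at least $\delta_{k-1}(J)-C'$ extensions outside $Z$, and all of them have value $\varphi(v)$. Since $(k+1)(h-t-C')>n$, there are at most $k$ values.

If there were only one value $a$, then $ka=0$. A matching $M$ covering $Z$ can be found greedily, and it would satisfy $\varphi(V\setminus V(M))=0$ because $k\mid n$. So there are at least two values. ∎

### 6.3 Partite systems

The divisibility barrier in [KM, Theorem 2.10] can also be made exact. Unlike [KM], we do not control how the matching is distributed among the $k$-sets of parts.

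**Theorem 10.** *Let $r\ge k$ and $1/n\ll1/C\ll\alpha\ll\beta,1/r$. Let $J$ be an $r$-partite $k$-system, with parts of size $n$, containing all singletons. Suppose that, for each $j\in[k-1]$:*

- *every $j$-edge has at least $(1-j/k-\alpha)n$ extensions in each part that it misses;*
- *every set with $\lfloor jn/k\rfloor$ vertices in each part spans at least $\beta n^{j+1}$ edges of $J_{j+1}$.*

*Then $J_k$ has a perfect matching if and only if it has no $C$-bounded divisibility barrier.*

*Proof.* By [KM, Lemma 7.2], these hypotheses give a fractional perfect matching, even with $2\alpha$ and $\beta/2$ in place of $\alpha$ and $\beta$. We check the hypotheses of Theorem 3.

A matching with at most $C$ edges extends greedily to one with exactly $C$ edges on each $k$-set of parts. Deleting it leaves equal parts, and the cited lemma applies to the remainder.

For flatness we use many fractional matchings, as in [H2]. Put $\theta_j=(\alpha n/k)^{k-j}$, and choose $\lfloor\theta_1\rfloor$ fractional perfect matchings in turn. The *load* of a set is the total weight given so far to edges containing it. Before each choice, delete from $J$ all $j$-sets of load greater than $\theta_j$, for $2\le j\le k$.

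A surviving $j$-edge has lost at most $k\theta_j/\theta_{j+1}=\alpha n$ extensions. At most $2^krn\theta_1/\theta_j\le2^kr\alpha n^j$ sets of size $j$ have been deleted. So the cited lemma applies every time. Each $k$-edge ends with load at most $2$, so the average of the chosen fractional matchings is $O_{k,r,\alpha}(1)$-flat. ∎

### 6.4 Minimum degree conditions

Finally, we check that Theorem 2(a) covers the settings of [KKM, H1, GH]. If $k\mid n$ and $H$ has minimum codegree at least $n/k$, add complete lower levels and apply Lemma 8 with $t=0$.

Suppose instead that the relative minimum $\ell$-degree of $H$ exceeds the fractional matching threshold by a fixed amount. Take a large constant $s$, and call an $s$-set *good* if it spans a fractional perfect matching. By the inheritance lemma for minimum degree in [L], all but a fraction $\varepsilon=\exp(-\sqrt s)$ of the $s$-sets containing any given vertex retain half the degree surplus. These sets are good.

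Give each good set weight $1/N$, where $N=\binom{n-1}{s-1}$. The vertex totals $d_v$ then lie in $[1-\varepsilon,1]$. For each pair $u,v$, there are at least $N/2$ sets $B$ of size $s-1$ with both $B\cup\{u\}$ and $B\cup\{v\}$ good. Move total weight $(d_u-d_v)/n$ from the former sets to the latter, spread evenly over these $B$.

This equalises the vertex totals and changes each weight by at most $2s\varepsilon/N<1/N$. Rescale, and replace each good set by a fractional perfect matching inside it. Every edge lies in at most $n^{s-k}$ good sets, so we obtain an $O(1)$-flat fractional perfect matching of $H$.
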